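\documentclass[11pt,oneside,notitlepage]{report}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
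\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\tGL}{\widetilde{\GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\bar{\mathbf n}}
\newcommand{\tm}{\tilde{\mathbf m}}
\newcommand{\bd}{\mathbf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\si}{\mathsf i}
\newcommand{\sj}{\mathsf j}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{A relative trace formula for the symplectic--metaplectic Gan--Gross--Prasad model: the fundamental lemma and smooth transfer}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We set up a comparison of relative trace formulas for Fourier--Jacobi periods on $\Sp(2n)\times\Mp(2n)$, the other side being on $\GL_{2n+1}\times\GL_{2n}$. We match the regular orbits and prove two local theorems for all $n$: smooth transfer exists in both directions over every $p$-adic field, and the fundamental lemma for the unit elements holds for every odd $p$.
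\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{The Gan--Gross--Prasad conjecture for Fourier--Jacobi periods}

Fix a number field $k$, a nontrivial character $\psi$ of $k\backslash\A$ and a symplectic space $W$ of dimension $2n$ over $k$. Each vector $\phi$ of the Weil representation $\omega_\psi$ gives a theta series $\vartheta(\cdot,\phi)$ on $\Mp(W)(\A)$. For a cuspidal representation $\pi$ of $\Sp(W)(\A)$ and a genuine cuspidal representation $\tilde\pi$ of $\Mp(W)(\A)$, the \emph{Fourier--Jacobi period} is
\[
\int_{[\Sp(W)]}\varphi(h)\tilde\varphi(h)\overline{\vartheta(h,\phi)}\,dh,\qquad\varphi\in\pi,\ \tilde\varphi\in\tilde\pi,
\]
where $[G]=G(k)\backslash G(\A)$. For generic parameters, Gan, Gross and Prasad \cite{GGP} predict that some member of the packet of $\pi\boxtimes\tilde\pi$ carries this period exactly when $L_\psi(\frac12,\pi\times\tilde\pi)\ne0$. Xue \cite{Xue} refined the prediction to a formula of Ichino--Ikeda type. This is one of the four families in \cite{GGP}. The others are the Bessel and Fourier--Jacobi periods on unitary groups and the Bessel periods on orthogonal groups.

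\subsection*{The unitary and orthogonal cases}
Comparisons of relative trace formulas are available for those three families.
\begin{itemize}
\item For unitary Bessel periods the comparison is due to Jacquet and Rallis \cite{JR}. Its fundamental lemma was proved by Yun and Gordon \cite{Yun} for large $p$, and by Beuzart-Plessis \cite{BP} for all $p$. Smooth transfer over $p$-adic fields is a theorem of W.~Zhang \cite{Zhang}. These two local results underlie the proof of the global conjecture \cite{BPLZZ,BPCZ}.
\item For unitary Fourier--Jacobi periods the comparison was proposed by Liu \cite{Liu} and completed by Boisseau, Lu and Xue \cite{BLX}.
\item For $\mathrm{SO}(2n+1)\times\mathrm{SO}(2n)$, Mao and Wan \cite{MW} recently gave a comparison involving exceptional theta forms. They prove its unit fundamental lemma when the residue field has odd cardinality greater than $3$, and they state smooth transfer as a conjecture.
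\end{itemize}

\subsection*{The symplectic--metaplectic case}
The known results for the fourth family come from other methods. Ginzburg, Jiang and Rallis \cite{GJR} used residual Eisenstein series to pass from a nonzero period to a nonzero central value. Through the theta correspondence, Atobe \cite{Atobe} proved the $p$-adic local conjecture, and Xue \cite{Xue} related his formula to the Ichino--Ikeda conjecture. The lack of a trace formula approach outside the unitary groups is pointed out, for instance, in the introduction of \cite{HK}. To our knowledge, no fundamental lemma or transfer theorem has been available for $\Sp(2n)\times\Mp(2n)$. We prove both.

\section{The relative trace formulas}

\subsection*{The setting}
The functorial lift of $\pi$ to $\GL_{2n+1}$ is of orthogonal type, a property detected by the period against two exceptional theta forms \cite{BG}. The lift of $\tilde\pi$ to $\GL_{2n}$ is of symplectic type, a property detected by the Shalika period \cite{JS}. The central value is given by the Rankin--Selberg period over the diagonal $\GL_{2n}$. The linear relative trace formula combines these three periods (Definition \ref{def:RTF}).

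\subsection*{The unfolding}
The symplectic side unfolds to the orbital integrals $I_f$ of functions $f\in C_c^\infty(\Sp(W)\times W)$ under $\Sp(W)$. The linear side unfolds to $\GL_n$-orbital integrals $J_\Xi$ on triples $(A,x,r)$, consisting of a matrix, a column and a row. Its test vectors $\Xi$ lie in $\Omega=\theta\otimes\bar\theta$, where $\theta$ is an exceptional representation of the double cover of $\GL_{2n+1}$. On both sides the regular orbits are indexed by the set $\cA_n$ of pairs $(P,Q)$ of coprime polynomials, with $P$ monic of degree $n$ and $\deg Q<n$.

The global unfolding is only formal here, and its role is to identify these integrals. The theorems are local and do not depend on it.

\subsection*{Main results}
Let $F$ be a finite extension of $\mathbb Q_p$ and let $n\ge1$.

\medskip\noindent\textbf{Theorem A} (Theorem \ref{thm:FL})\textbf{.} \emph{Suppose that $p$ is odd and the data are unramified. If $(g,w)\in\Sp(W)\times W$ has invariants $(P,Q)\in\cA_n$, then the orbital integral at $(P,Q)$ of the spherical vector of $\Omega$ equals the number of selfdual lattices $L\subset W$ with $gL=L$ and $w\in L$.}

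\medskip\noindent\textbf{Theorem B} (Theorem \ref{thm:transfer})\textbf{.} \emph{For every $p$, the spaces $\{J_\Xi:\Xi\in\Omega\}$ and $\{I_f:f\in C_c^\infty(\Sp(W)\times W)\}$ of functions on $\cA_n$ are equal.}

\section{Outline of the proof}

Chapter \ref{ch:Lie} reduces both theorems to a Lie algebra model, in which $\Sp(W)$ acts on pairs $(X,w)\in\mathfrak{sp}(W)\times W$. For the fundamental lemma we use the method of Jacquet \cite{Jac} and Beuzart-Plessis \cite{BP}. One shows that the difference $\Phi$ of the two basic orbital integrals has too many symmetries to be nonzero.

The obstacle is that $W$ has no invariant quadratic form. Its substitute $\nu=\ip w{Xw}$ degenerates with $X$. As a result, Fourier analysis in $w$ only confines $\Phi$ to the topologically nilpotent $X$. To go further we use the Fourier transform in $X$. It exchanges multiplication by $\psi(t\nu)$ with the translation $(P,Q)\mapsto(P-tQ,Q)$. Each bound on $\nu$ over the support of $\Phi$ thus gives a translation invariance, which in turn improves the bound. Iteration yields $\Phi=0$ (Chapter \ref{ch:FL}).

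We therefore need to know that the Fourier transform in $X$ corresponds to a Weyl element of $\GL_{2n+1}$ acting on $\theta$ (Theorem \ref{thm:fourier}). Chapter \ref{ch:fourier} proves this by induction on $n$. Integration along the lines $(P-tQ,Q)$ lowers the rank, and it turns a lower unipotent element of $\Mp_2(F)$ into the same product of three unipotent operators on both sides.

For smooth transfer (Chapter \ref{ch:transfer}) we follow the scheme of \cite{Zhang}. Away from the nilpotent cone, descent leads to smaller rank and to Zhang's theorem. On the cone we prove two vanishing theorems, which play the part that \cite{Aiz} plays in the unitary case. The symplectic one uses the translation and homogeneity arguments of \cite{AGRS,Sun}. The linear one also requires the exponents of the degenerate Fourier coefficients of $\theta$.

Several techniques are taken from \cite{MW}: the expansion of theta forms along the Shalika radical, the normalization of their coefficients by a cyclic vector, the use of a Heisenberg quotient of $\theta$, and the reduction to a Lie model by two Cayley transforms. No theorem of that paper is assumed.

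\section{Remaining steps}

We do not prove the global conjecture. A proof through this comparison would still require the convergence and regularization of the two distributions, archimedean transfer, the fundamental lemma for the full Hecke algebra, and the spectral comparison.

\chapter{Notation and background}

This chapter records the results that we quote. It also introduces the functionals $\ell_{S,x}$ from which the linear orbital integrals are built. The proofs of Lemmas \ref{lem:stalk} and \ref{lem:ell} are in Appendix \ref{app}.

\section{Fields, frequencies and Weil representations}

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\cO$, uniformizer $\varpi$ and a nontrivial additive character $\psi$. The Hilbert symbol of a finite \'etale $F$-algebra $K$, that is, the product of the symbols of its factors, is written $(\cdot,\cdot)_K$. Put $E=F^n$ (columns), let $E^*$ be the space of rows, and write $S^h=h^{-1}Sh$. The space of locally constant compactly supported maps from $Z$ to $V$ is $\cS(Z,V)$.

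A smooth representation of a vector group is the space of compactly supported sections of a sheaf on the dual group, whose stalks are the twisted Jacquet modules \cite{BZ}. We call the points of the dual group \emph{frequencies}. Thus a vector has compact support in the frequency, and it can be multiplied by any locally constant function of the frequency. We use Frobenius descent and the localization principle for equivariant functionals on such sheaves \cite[\S1]{Ber}.

Put $\bn(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\bl(t)=\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, and use the same symbols for their canonical lifts to $\Mp_2(F)$. We write $\tm(\lambda)$ for a lift of $\diag(\lambda,\lambda^{-1})$. The Weil representation on $\cS(V)$ attached to a nondegenerate quadratic form $q$ acts as follows.
\begin{itemize}
\item $\bn(t)$ multiplies a function by $\psi(tq)$.
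\item $\bl(t)$ multiplies its Fourier transform by $\psi(-tq)$. The Fourier kernel is $\psi(q(v+v')-q(v)-q(v'))$.
\item $\tm(\lambda)\phi(v)=\gamma_q(\tm(\lambda))|\lambda|^{\dim V/2}\phi(\lambda v)$, where the unitary character $\gamma_q$ depends only on the Witt class of $q$. For a binary form, $\gamma_q$ is the discriminant character.
\end{itemize}
For $q(x,r)=rx$, the partial Fourier transform $\hat\phi(x,y)=\int\phi(x,r)\psi(ry)\,dr$ turns this action into right translation of $(x,y)$.

\section{The metaplectic cover and the exceptional representations}

Let $\tGL_N$ be the double cover of $\GL_N(F)$ of \cite{KP,BLS}. We need the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item Unipotent subgroups split uniquely, compatibly with conjugation. A unipotent element always stands for its canonical lift. The inverse image of a root $\SL_2(F)$ is the nonsplit cover $\Mp_2(F)$.
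\item\label{C:comm} If $K\subset\Mat_N(F)$ is \'etale of degree $N$, then lifts of $g,g'\in K^\times$ have commutator $(\det g,\det g')_F(g,g')_K$ \cite[Proposition 0.1.5]{KP}. Lifts of elements $g,g'$ in complementary diagonal blocks have commutator $(\det g,\det g')_F$.
\item For odd $p$ the cover splits over $\GL_N(\cO)$. We fix a splitting. It is canonical on unipotent elements.
\end{enumerate}

Let $N$ be odd, and let $\theta$ be an exceptional representation of $\tGL_N$ with unitary central character \cite{KP}. For $N=1$ this is a character. We usually write $g\xi$ for $\theta(g)\xi$. For the facts below see \cite[\S5]{Kable} and \cite[Theorem 1.2]{Kaplan}. The case $p=2$ is covered by \cite{Kaplan,Yam}, and (E3) also uses \cite{GP}. Jacquet modules are not normalized.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E:Jac} Let $\sigma$ be a cocharacter with weights $u_1,\dots,u_N$ on $F^N$, and let $N^+$ be the unipotent group of positive $\sigma$-weight. For $\lambda\in F^{\times2}$, a lift of $\sigma(\lambda)$ acts on $\theta_{N^+}$ by a scalar of absolute value $|\lambda|^{\frac14\sum_{a<b}|u_a-u_b|}$. For a Borel subgroup and a simple root $\alpha$, the Steinberg element $h_\alpha(\lambda^2)$ acts on the Jacquet module by exactly $|\lambda|$, for all $\lambda\in F^\times$.
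\item\label{E:der} Let $N\ge3$. Single out two coordinates $0,\sj$, and let $\flat$ be the set of the others. Write $u_{ab}(X)$ for the identity matrix plus the block $X$ in position $(a,b)$. Let $\pi_0$ be the projection of $\theta$ to its largest quotient on which $u_{0\flat}(y)u_{0\sj}(z)$ acts by $\psi(z)$. On this quotient the $u_{\sj\flat}(y)$ act trivially, and $\tGL_{N-2}$ acts by $|\det|^{-1/2}\theta^\flat$. Here $\theta^\flat$ is again exceptional with unitary central character.
\item\label{E:three} For $N=3$, the Jacquet module along a maximal parabolic subgroup is, as a representation of $\Mp_2(F)$, a direct sum of even parts of Weil representations of forms $ay^2$.
\end{enumerate}
In the setting of \ref{E:der}, put $\phi_\xi(v)=\pi_0(u_{\flat\sj}(v)\xi)$. By the Stone--von Neumann theorem, $\xi\mapsto\phi_\xi$ identifies the $(u_{0\sj},\psi)$-coinvariants of $\theta$ with $\cS(F^{N-2},\theta^\flat)$. For $g\in\tGL_{N-2}$ we have
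\begin{equation}\label{eq:FJ}
\phi_{u_{0\flat}(y)\xi}(v)=\psi(-yv)\phi_\xi(v),\qquad
\phi_{g\xi}(v)=|\det g|^{-1/2}\theta^\flat(g)\phi_\xi(g^{-1}v).
\end{equation}

The data are called \emph{unramified} if $p$ is odd, $\psi$ has conductor $\cO$, and $\theta$ has a nonzero $\GL_N(\cO)$-fixed vector $\xi^\circ$. In that case the stabilizer of a lattice in a general linear group has volume one, and so does the stabilizer of a selfdual lattice in a symplectic group.

\section{The Fourier coefficients}

From now on $N=2n+1$. Divide the coordinates into blocks $1,2,0$ of sizes $n,n,1$, and put $d_h=\diag(h,h,1)$ and $m_C=\diag(C,1_n,1)$. The abelian group $U=\{u_{12}(X)u_{02}(y)\}$ has the characters $\psi(\tr SX+yx)$. Its frequencies are therefore the matrices $M=(S|x)$, which we regard as maps from the blocks $(1,0)$ to the block $2$.

Let $\theta_M$ be the stalk at $M$ and $\cL_M$ its dual space. If $g$ lies over the Levi element $(b,a)\in\GL_{n+1}\times\GL_n$, then $\cL_M\circ g=\cL_{a^{-1}Mb}$. In particular $d_h$, $m_C$, $u_{10}(v)$ and $u_{01}(y)$ move $(S|x)$ to, respectively,
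\begin{equation}\label{eq:moves}
(S^h|h^{-1}x),\qquad(SC|x),\qquad(S|x+Sv),\qquad(S+xy|x).
\end{equation}

Let $\si,\sj$ be the first coordinates of the blocks $1,2$, and let $1',2'$ denote their remaining coordinates. We apply \ref{E:der}, with $1',2',\si$ serving as the blocks $1,2,0$ of $\theta^\flat$. Define a surjection $\pi:\theta\to\theta^\flat$ by
\[
\pi(\xi)=\int_{F^{n-1}}\int_F\phi_\xi(v,0,s)\,ds\,dv.
\]

\begin{lemma}\label{lem:stalk}
\begin{enumerate}[label=(\alph*)]
\item If $S=\left(\begin{smallmatrix}0&0\\x'&S'\end{smallmatrix}\right)$, then $\pi$ induces $\theta_{(S|e_1)}\simeq\theta^\flat_{(S'|x')}$.
\item If $M$ has rank $n$, then $\cL_M$ is a line. The unipotent elements of the Levi stabilizer of $M$ act trivially on it.
\item Let $M$ be arbitrary, and let $\sigma$ be a cocharacter of its Levi stabilizer. Let $\alpha,\alpha',\kappa,\gamma$ run over the weights of $\sigma$ on the source, target, kernel and cokernel of $M$, and assume that always $\kappa\ge\gamma$. Let $\Lambda\in\cL_M$ be fixed by unipotent elements of the stabilizer whose images generate the subgroup of positive $\sigma$-weight in $\GL(\ker M)\times\GL(\coker M)$. Then, for $\lambda\in F^{\times2}$, a lift of $\sigma(\lambda)$ multiplies $\Lambda$ by a scalar of absolute value $|\lambda|^e$, where
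\[
e=\frac12\sum_{\alpha,\alpha'}(\alpha-\alpha')
+\frac14\Bigl(\sum_{\{\kappa,\kappa'\}}|\kappa-\kappa'|+\sum_{\{\gamma,\gamma'\}}|\gamma-\gamma'|-\sum_{\kappa,\gamma}(\kappa-\gamma)\Bigr).
\]
Weights are counted with multiplicity, and braces denote unordered pairs.
\end{enumerate}
\end{lemma}

The lifts $\tilde d_h$ act on the line $\cL_{(1|0)}$ by a character $\beta$. By (c), $|\beta(\tilde d_h)|=|\det h|^{-1/2}$. The operators
\[
\bd(h)=\beta(\tilde d_h)^{-1}\theta(\tilde d_h)
\]
form a smooth representation of $\GL_n(F)$ itself.

Call $(S,x)$ \emph{cyclic} if $F[S]x=E$. A cyclic pair is uniquely conjugate to a pair (companion matrix, $e_1$). Moreover, $y\mapsto\det(T-S-xy)$ is a bijection onto the monic polynomials of degree $n$. Hence the group generated by the $d_h$ and the $u_{01}(y)$ acts simply transitively on cyclic pairs. So there are nonzero $\ell_{S,x}\in\cL_{(S|x)}$, indexed by the cyclic pairs and unique up to a common scalar, such that
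\begin{equation}\label{eq:ell}
\ell_{S^h,h^{-1}x}=\ell_{S,x}\circ\bd(h),\qquad\ell_{S+xy,x}=\ell_{S,x}\circ u_{01}(y).
\end{equation}
For each $\xi$, the function $(S,x)\mapsto\ell_{S,x}(\xi)$ is locally constant and has bounded support. We use the same notation in every rank.

\begin{lemma}\label{lem:ell}
\begin{enumerate}[label=(\alph*)]
\item The functionals on $\theta^\flat$ can be scaled so that
\[
\ell_{S,e_1}=\ell_{S',x'}\circ\pi\circ u_{01}((d,r'))\qquad\text{for }S=\begin{pmatrix}d&r'\\x'&S'\end{pmatrix}\text{ with $(S',x')$ cyclic}.
\]
\item Let $E=E_0\oplus E_1$. There is a surjection $\Pi_0$ from $\theta$ onto an exceptional representation $\theta_0$ of $\tGL_{2\dim E_0+1}$, with unitary central character, such that $\ell_{S_0,x_0}\circ\Pi_0$ spans $\cL_{(S_0\oplus1|x_0)}$ and
\[
\ell_{S_0,x_0}\circ\Pi_0\circ\bd(h_0\oplus h_1)=\ell_{S_0^{h_0},h_0^{-1}x_0}\circ\Pi_0.
\]
\item Suppose that the data are unramified. Then $\pi\xi^\circ$ is a nonzero spherical vector. So is $\Pi_0\xi^\circ$, if $\cO^n$ splits along $E_0\oplus E_1$. The $\ell_{S,x}$ can be scaled so that
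\[
\cW(S,x):=\ell_{S,x}(\xi^\circ)
\]
equals $1$ on the integral pairs that are cyclic modulo $\varpi$. The function $\cW$ is $\GL_n(\cO)$-invariant and is supported on integral pairs.
\end{enumerate}
\end{lemma}

For unramified data we always use this normalization. We put $\cW(S,x;\Lambda)=\cW(S^h,h^{-1}x)$ for a lattice $\Lambda=h\cO^n$.

\chapter{Unfolding and the local statements}

\section{The unfolding}

This section is a formal computation over a number field. It explains the definitions of \S\ref{sec:local}, and no proof uses it. Let $\mathrm{Sh}=\{u_{12}(X)d_h\}\subset\GL_{2n}$ be the Shalika subgroup, with character $\psi_{\rm Sh}=\psi(\tr X)$. Let $\Theta_1,\Theta_2$ be exceptional theta forms on $\tGL_{2n+1}(\A)$, and write $K_f$ for the automorphic kernel of a test function $f$.

\begin{definition}\label{def:RTF}
The symplectic and linear relative trace formulas are
\begin{align*}
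\mathbf I&=\int_{[\Sp(W)]^2}K_{f_0}(h_1,h_2)K_{\tilde f}(h_1,h_2)\overline{\vartheta(h_1,\phi_1)}\vartheta(h_2,\phi_2)\,dh_1\,dh_2,\\
\mathbf J&=\int_{[\GL_{2n}]}\int_{[\mathrm{Sh}]}\int_{[\GL_{2n+1}]}K_{f_1}(g,s)K_{f_2}(g,g')\psi_{\rm Sh}(s)^{-1}\Theta_1(g')\overline{\Theta_2(g')}\,dg'\,ds\,dg.
\end{align*}
Here $f_0,\tilde f,f_1,f_2$ are test functions on $\Sp(W)$, $\Mp(W)$, $\GL_{2n}$ and $\GL_{2n+1}$.
\end{definition}

\subsection*{The symplectic side}
Poisson summation gives $\vartheta(h,\phi_2)\overline{\vartheta(h,\phi_1)}=\sum_{w\in W(k)}(\omega_\psi(h^{-1}w)\phi_2,\phi_1)$, where $W$ acts through the Heisenberg group. Thus $\mathbf I$ is the integral over $[\Sp(W)]$ of $\sum_{g,w}f(h^{-1}gh,h^{-1}w)$, with
\[
f(g,w)=\int f_0(gu)\tilde f(\tilde u)\bigl(\omega_\psi(w)\omega_\psi(\tilde u)\phi_2,\phi_1\bigr)\,du.
\]
At a finite place these functions span $\cS(\Sp(W)\times W)$. The unit data give the characteristic function of $\Sp(L)\times L$, for a selfdual lattice $L$.

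\subsection*{The linear side}
Absorb $f_1,f_2$ into the theta forms. Then $\mathbf J$ is the integral of $\Theta_1\bar\Theta_2\psi_{\rm Sh}^{-1}$ over $[\mathrm{Sh}]$. The integration over $X$ retains the frequencies $(1|v)$ of the product, and by \eqref{eq:moves} these are the translates of $(1|0)$ by the rational elements $u_{10}(v)$. Expand both factors along $U$ and apply Poisson summation in $v$. This gives
\[
\mathbf J=\int_{[\GL_n]}\sum_{A,x,r}\int_{\A^n}\bigl(\Theta_{1,(A|x)}\overline{\Theta_{2,(A-1|x)}}\bigr)(u_{10}(v)d_h)\,\psi(-rv)\,dv\,dh.
\]
By automorphy, the global coefficients obey \eqref{eq:ell} for rational $h$ and $y$. Their local counterparts are therefore the $\ell_{A,x}$, and no further transfer factor appears.

\section{Matching, the fundamental lemma and smooth transfer}\label{sec:local}

We return to $F$. Let $\cA_n$ be as in the introduction, and let $\nu=\nu(Q)$ be the coefficient of $T^{n-1}$ in $Q$.

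\subsection*{Regular orbits}
The group $\GL_n(F)$ acts on $\cZ=\Mat_n(F)\times E\times E^*$ by $(A,x,r)\cdot h=(A^h,h^{-1}x,rh)$. The invariants of a triple are defined by
\[
P=\det(T-A),\qquad Q/P=r(T-A)^{-1}x.
\]
For $g\in\Sp(W)$ put $A=\frac14(2+g+g^{-1})$ and $Y=\frac14(g-g^{-1})$, so that $Y^2=A(A-1)$ and $g=2A-1+2Y$. For $X\in\fg=\mathfrak{sp}(W)$ put $A=X^2$ and $Y=X$. The invariants of $(g,w)$, or of $(X,w)$, are defined by
\[
P^2=\det(T-A),\qquad Q/P=\ip w{Y(T-A)^{-1}w}.
\]
A datum is \emph{regular} if $P$ and $Q$ are coprime.

\begin{proposition}[Matching]\label{prop:matching}
In each of the three cases, the invariants make the regular locus a principal bundle over $\cA_n$, with group $\GL_n(F)$ or $\Sp(W)$.
\end{proposition}
\begin{proof}
Write $Q/P=\sum m_iT^{-i-1}$. Coprimality is equivalent to the invertibility of $H=(m_{i+j})_{0\le i,j<n}$. In the linear case the $A^ix$ with $i<n$ then form a basis, in which $(A,x,r)$ is given by the coefficients of $P$ and the $m_i$.

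In the symplectic cases $A$ is selfadjoint, $Y$ is skewadjoint, and $P(A)=0$. The vectors $A^iw,YA^iw$ with $i<n$ have Gram matrix $\left(\begin{smallmatrix}0&H\\-H&0\end{smallmatrix}\right)$. So they form a basis, in which the form, $A$, $Y$ and $w$ depend only on $(P,Q)$. Conversely, these formulas define a datum for every $(P,Q)\in\cA_n$. Symplectic bases can be chosen continuously in a neighbourhood of any given Gram matrix, which provides local sections.
\end{proof}

\subsection*{Orbital integrals}
Let $\Omega=\theta\otimes\bar\theta$, which is a representation of $\GL_{2n+1}(F)$. For $\Xi\in\Omega$ and $(A,x)$ cyclic, put
\[
K_\Xi(A,x,r)=\int_E(\ell_{A,x}\otimes\bar\ell_{A-1,x})\bigl(\Omega(u_{10}(v))\Xi\bigr)\psi(-rv)\,dv.
\]
Since $|\beta|^2=|\det|^{-1}$, we have $K_{\Omega(d_h)\Xi}(z)=K_\Xi(z\cdot h)$. For regular $z$ and $(g,w)$ with invariants $(P,Q)$, and for $f\in\cS(\Sp(W)\times W)$, define
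\[
J_\Xi(P,Q)=\int_{\GL_n(F)}K_\Xi(z\cdot h)\,dh,\qquad I_f(P,Q)=\int_{\Sp(W)}f(h^{-1}gh,h^{-1}w)\,dh.
\]

\begin{lemma}\label{lem:kernels}
The kernels $K_\Xi$ are exactly the functions $z\mapsto(\ell_{A,x}\otimes\bar\ell_{A-1,x})(\mathsf F(z))$ with $\mathsf F\in\cS(\cZ,\Omega)$. For unramified data and $\Xi=\xi^\circ\otimes\bar\xi^\circ$,
\[
K_\Xi(A,x,r)=\cW(A,x)\,\overline{\cW(A-1,x)}\,\mathbf 1_{\cO^n}(r).
\]
\end{lemma}
\begin{proof}
The functional $\ell_{A,x}\otimes\bar\ell_{A-1,x}$ factors through the stalk $\Omega_{(1|0)}$. By the Stone--von Neumann theorem, the maps $v\mapsto\Omega(u_{10}(v))\Xi$, with values in this stalk, run over $\cS(E,\Omega_{(1|0)})$. So the kernels are the stated expressions with $\mathsf F\in\cS(E^*,\Omega)$ depending on $r$ alone. The first assertion follows on multiplying the first tensor factor by functions of its frequency $(A|x)$.

For the spherical vector, the integrand vanishes unless $x+Av$ and $x+(A-1)v$ are integral. Then $v$ is integral, and $u_{10}(v)$ fixes $\Xi$.
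\end{proof}

By Proposition \ref{prop:matching} and Lemma \ref{lem:kernels}, both orbital integrals converge and are locally constant on $\cA_n$. The basic ones are
\begin{align*}
J^\circ(P,Q)&=\sum_{\Lambda\subset E,\ r\Lambda\subset\cO}\cW(A,x;\Lambda)\,\overline{\cW(A-1,x;\Lambda)},\\
I^\circ(P,Q)&=\#\{L\subset W\text{ selfdual}:\ gL=L,\ w\in L\}.
\end{align*}

\begin{theorem}[Unit fundamental lemma]\label{thm:FL}
For unramified data, $J^\circ=I^\circ$ on $\cA_n$.
\end{theorem}

\begin{theorem}[Smooth transfer]\label{thm:transfer}
Let $p$, $\psi$ and $\theta$ be arbitrary. For every $f$ there is a $\Xi$ with $J_\Xi=I_f$, and for every $\Xi$ there is such an $f$.
\end{theorem}

\chapter{Reduction to the Lie model}\label{ch:Lie}

\section{The Lie model}

The test spaces are $\cV=\cS(E^*,\theta)$ and $\cV'=\cS(\fg\times W)$. The group $\GL_n(F)$ acts on $\cV$ by $(h\Psi)(r)=\bd(h)\Psi(rh)$. For $(S,x,r)$ and $(X,w)$ with invariants $(P,Q)\in\cA_n$, put
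\[
\cJ_\Psi(P,Q)=\int_{\GL_n(F)}\ell_{S^h,h^{-1}x}(\Psi(rh))\,dh,\qquad
\cI_\varphi(P,Q)=\int_{\Sp(W)}\varphi(h^{-1}Xh,h^{-1}w)\,dh.
\]
These functions are locally constant. As before, the linear integrands are exactly the functions $z\mapsto\ell_{S,x}(\mathsf F(z))$ with $\mathsf F\in\cS(\cZ,\theta)$. We say that $\Psi$ and $\varphi$ \emph{match} if $\cJ_\Psi=\cI_\varphi$.

For unramified data, the basic vectors are $\Psi^\circ=\mathbf 1_{\cO^n}\otimes\xi^\circ$ and $\varphi^\circ=\mathbf 1_{\mathfrak{sp}(L)\times L}$, with $L$ selfdual. Their orbital integrals are
\[
\cJ^\circ=\sum_{r\Lambda\subset\cO}\cW(S,x;\Lambda),\qquad
\cI^\circ=\#\{L\text{ selfdual}:\ XL\subset L,\ w\in L\}.
\]
For $n=0$ both test spaces are $\mathbb C$, the set $\cA_0$ is a point, and $\cJ^\circ=\cI^\circ=1$.

\begin{theorem}\label{thm:LieFL}
For unramified data, $\cJ^\circ=\cI^\circ$.
\end{theorem}

\begin{theorem}\label{thm:Lietransfer}
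Every vector of $\cV$ matches a vector of $\cV'$, and conversely.
\end{theorem}

In this chapter we deduce the main theorems from these two statements, taken in all ranks.

\section{The factorization}

Suppose that $P=P_0P_1$ with coprime monic factors, $P_0(1)\ne0$ and $P_1(0)\ne0$. Then $E=E_0\oplus E_1$ and $W=W_0\oplus W_1$, and all data split accordingly. On either space put
\[
C=C_0\oplus C_1=(A_0-1)\oplus A_1,\qquad S_0=1+(A_0-1)^{-1},\qquad S_1=1-A_1^{-1}.
\]
On $W_i$ put $X_i=YC_i^{-1}$. These are the Cayley transforms $(g+1)(g-1)^{-1}$ on $W_0$ and $(g-1)(g+1)^{-1}$ on $W_1$, and $X_i^2=S_i$. By partial fractions, $(A,x,r)$ and $(g,w)$ have the same invariants if and only if, for $i=0,1$,
\begin{equation}\label{eq:factors}
(S_i,\,x_i,\,r_iC_i^{-1})\quad\text{and}\quad(X_i,w_i)\quad\text{have the same invariants.}
\end{equation}
Let $\Pi_0$ be the map of Lemma \ref{lem:ell}(b), and let $\Pi_1$ be its analogue with $E_0$ and $E_1$ exchanged.

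\begin{lemma}\label{lem:split}
On block diagonal cyclic pairs as above,
\[
\ell_{A,x}\otimes\bar\ell_{A-1,x}=c\cdot(\ell_{S_0,x_0}\otimes\bar\ell_{S_1,x_1})\circ\bigl(\Pi_0u_{10}(x_1)\otimes\overline{\Pi_1u_{10}(x_0)}\bigr)\circ\Omega(m_C),
\]
where $c$ is a nowhere vanishing, locally constant function of $(P_0,P_1)$.
\end{lemma}
\begin{proof}
We have $(S_0\oplus1)C=A$ and $(1\oplus S_1)C=A-1$. By \eqref{eq:moves}, both functionals span the line $\cL_{(A|x)}\otimes\bar\cL_{(A-1|x)}$. Their ratio is locally constant in $(A,x)$. It is invariant under $\GL(E_0)\times\GL(E_1)$, by \eqref{eq:ell} and Lemma \ref{lem:ell}(b). No sign arises from conjugating $m_C$, because $\Omega$ is a representation of the linear group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FL}, assuming Theorem \ref{thm:LieFL}]
Both sides vanish unless $P,Q\in\cO[T]$. In that case Hensel's lemma gives $P=P_0P_1$, with $P_0$ congruent to a power of $T$ and $P_1(0)\in\cO^\times$. The two projectors and $C^{\pm1}$ lie in $\cO[A]$, and $\cO[S_i]=\cO[A_i]$.

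A lattice $L$ satisfies $gL=L$ exactly when it is stable under $A$ and $Y$. This means that $L=L_0\oplus L_1$ with $X_iL_i\subset L_i$. Hence $I^\circ$ is the product of the values of $\cI^\circ$ at the $(X_i,w_i)$.

Choose the basis of $E$ to be the union of bases of the lattices $\cO[A_i]x_i$. Every lattice contributing to $J^\circ$ is $A$-stable and contains $x$, so it has the form $\Lambda_0\oplus\Lambda_1$. In a basis adapted to this sum, $m_C$ and the $u_{10}(x_i)$ lie in $\GL_{2n+1}(\cO)$. Lemmas \ref{lem:split} and \ref{lem:ell}(c) therefore give
\[
\cW(A,x;\Lambda)\overline{\cW(A-1,x;\Lambda)}=c'\,\cW(S_0,x_0;\Lambda_0)\overline{\cW(S_1,x_1;\Lambda_1)}
\]
for all $A$-stable $\Lambda\ni x$, with $c'$ independent of $\Lambda$. At $\Lambda=\cO[A]x$ all four weights are $1$, so $c'=1$. Also, $r\Lambda\subset\cO$ if and only if $r_iC_i^{-1}\Lambda_i\subset\cO$ for both $i$. Thus $J^\circ$ is the product of $\cJ^\circ$ and $\overline{\cJ^\circ}$ at the two triples in \eqref{eq:factors}. Since $\cI^\circ$ is real, the theorem follows.
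\end{proof}

\section{Descent}

Let $G$ be $\GL_n(F)$ or $\Sp(W)$, and let $\mathcal Y$ be the space of first components of the data. A \emph{slice} is a subset $\fu\subset\mathcal Y$, stable under a reductive subgroup $H$, such that $\fu\times^HG$ maps homeomorphically onto an open and closed subset $\fu^G$ of $\mathcal Y$.

\begin{lemma}\label{lem:slice}
Consider regular data with first component in $\fu$. On these data, the $G$-orbital integrals of the integrands supported over $\fu^G$ form the same space as the $H$-orbital integrals of all integrands.
\end{lemma}
\begin{proof}
The support of an integrand of the first kind has relatively compact image in $H\backslash G$. So its $G$-orbital integral is a finite linear combination of $H$-orbital integrals of its translates. Conversely, suppose that an integrand is fixed by a compact open subgroup $G_0$, and multiply it by the characteristic function of $\fu^{G_0}$. The $G$-orbital integral of the product is a positive constant times the original $H$-orbital integral.
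\end{proof}

Let $P_*$ be monic of degree $n$. By Harish-Chandra descent, the part of $\mathcal Y$ lying over a suitable small neighbourhood of $P_*$ is a finite disjoint union of sets $\fu^G$. We use two forms of this fact.
\begin{enumerate}[label=(\roman*)]
\item For a coprime factorization of $P_*$, there is a single slice of block diagonal elements, with $H=\GL(E_0)\times\GL(E_1)$ or $\Sp(W_0)\times\Sp(W_1)$.
\item There is one slice for each semisimple conjugacy class over $P_*$. It is an invariant neighbourhood of a representative in its commutant, and $H$ is the centralizer.
\end{enumerate}
All our spaces of orbital integrals are modules over the locally constant functions of $P$. By a partition of unity, it suffices to compare them near each $P_*$.

\begin{proof}[Proof of Theorem \ref{thm:transfer}, assuming Theorem \ref{thm:Lietransfer}]
Write $P_*=T^kP_{1*}$ with $P_{1*}(0)\ne0$, and use (i). On the symplectic side, the Cayley transforms show that the orbital integrals near $P_*$ are spanned by the products $\cI_{\varphi_0}\cI_{\varphi_1}$, evaluated at the data \eqref{eq:factors}.

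On the linear side, the map $\Omega\to\theta_0\otimes\bar\theta_1$ in Lemma \ref{lem:split} is defined for all $(A,x)$ over the slice, cyclic or not. It is surjective, and its value on a fixed vector is locally constant in $(A,x)$. By Lemma \ref{lem:kernels} and a partition of unity, the restricted kernels are therefore exactly the functions $c\cdot(\ell_{S_0,x_0}\otimes\bar\ell_{S_1,x_1})(\mathsf F(z))$. Here $\mathsf F$ is any locally constant, compactly supported map to $\theta_0\otimes\bar\theta_1$. The factor $c$ depends only on $P$, so the orbital integrals near $P_*$ are spanned by the products $\cJ_{\Psi_0}\overline{\cJ_{\Psi_1}}$. Now apply Theorem \ref{thm:Lietransfer}, noting that the space of the $\cI_\varphi$ is stable under complex conjugation.
\end{proof}

\chapter{Fourier compatibility and the fundamental lemma}\label{ch:FL}

\section{Group actions}

For $y\in E$, respectively $y\in W$, put
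\[
\hat\Psi(y)=\int_{E^*}\Psi(r)\psi(ry)\,dr,\qquad\hat\varphi(X,y)=\int_W\varphi(X,w)\psi(2\ip wy)\,dw.
\]
For $w\in W$, let $w^2\in\fg$ be the map $v\mapsto\ip wvw$. Then $\tr(Xw^2)=\ip w{Xw}$.

The group $\Mp_2(F)$ acts on $\cV'$ in the variable $X$, by the Weil representation of $\frac12\tr X^2$. It acts on $\cV$ through $\theta$, by $\bn(t)\mapsto u_{12}(t1_n)$ and $\bl(t)\mapsto u_{21}(t1_n)$. The latter is the diagonal action of $n$ commuting root copies of $\Mp_2(F)$. Since $\dim\fg\equiv n\bmod2$, the kernel of $\Mp_2(F)\to\SL_2(F)$ acts by the same character on both spaces.

We define three further families of operators on both spaces:
\begin{align*}
\sa(t)\Psi(r)&=u_{02}(tr)\Psi(r),&\sa(t)\varphi(X,w)&=\psi(t\ip w{Xw})\varphi(X,w),\\
\sbb(t)\Psi(r)&=u_{01}(tr)\Psi(r),&\sbb(t)\varphi(X,w)&=\varphi(X+tw^2,w),\\
\widehat{\sa^\vee(t)\Psi}(y)&=u_{10}(ty)\hat\Psi(y),&\widehat{\sa^\vee(t)\varphi}(X,y)&=\psi(t\ip y{Xy})\hat\varphi(X,y).
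\end{align*}
All these operators commute with $\GL_n(F)$, respectively $\Sp(W)$. On both sides,
\begin{equation}\label{eq:relations}
\sbb(s)\bn(t)=\bn(t)\sbb(s)\sa(st),\qquad\sbb(s)=\sa(-s)\bl(-1)\sa(s)\bl(1).
\end{equation}
On $\cV$ these are identities of unipotent matrices. On $\cV'$ they follow from $\frac12\tr(X+sw^2)^2=\frac12\tr X^2+s\ip w{Xw}$, used before and after the Fourier transform in $X$.

Put $\sbb^\vee(s)=\sa^\vee(-s)\bl(-1)\sa^\vee(s)\bl(1)$. This operator sends $\hat\Psi(y)$ to $u_{20}(-sy)\hat\Psi(y)$, and $\hat\varphi(X,y)$ to $\hat\varphi(X+sy^2,y)$.

On either side, $\sa(t)$ multiplies an orbital integral $\Phi$ by $\psi(t\nu)$, and $\bn(t)$ multiplies it by $\psi(t\tr P)$. Here $\tr P$ is the sum of the roots of $P$. By \eqref{eq:ell} and the formula for the determinant of a rank one perturbation, $\sbb(t)$ replaces $\Phi(P,Q)$ by $\Phi(P-tQ,Q)$.

\begin{theorem}[Fourier compatibility]\label{thm:fourier}
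The space of matching pairs $(\Psi,\varphi)$ is stable under $\Mp_2(F)$ and under the operators $\sa(t)$, $\sbb(t)$ and $\sa^\vee(t)$.
\end{theorem}

We also need to describe $\sa^\vee$ for fixed $P$. Let $P$ be separable with $P(0)\ne0$. Put $K=F[T]/(P)$, let $\tau\in K$ be the class of $T$, and set $\eta=(\tau,\cdot)_K$ and $\psi_K=\psi\circ\Tr_{K/F}$. The formula $Q/P=\Tr_{K/F}(a/(T-\tau))$ identifies the fibre of $\cA_n$ over $P$ with $K^\times$, and $\nu=\Tr_{K/F}a$. Let $\mathrm{Ind}(\eta)$ be the unitary principal series of $\SL_2(K)$, realized on the smooth functions satisfying
\[
s\bigl(\bl(b)\diag(c,c^{-1})\gamma\bigr)=\eta(c)|c|_K^{-1}s(\gamma).
\]

\begin{proposition}\label{prop:fibre}
For each test vector $v$ on either side, with orbital integral $\Phi$, the function $\Phi(P,\cdot)$ is integrable on $K$. There is a unique $s_v\in\mathrm{Ind}(\eta)$ such that
\[
s_v(\bn(b))=\int_K\Phi(P,a)\psi_K(ab)\,da\qquad(b\in K).
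\]
Moreover, $s_{\sa^\vee(t)v}$ is the right translate of $s_v$ by $\bl(t\tau)$.
\end{proposition}

Both statements are proved in Chapter \ref{ch:fourier}.

\section{Unit descent}\label{sec:unit}

Suppose that $\nu=1$. Euclidean division gives $Q=P'$ and $P=(T-d)P'-Q'$, with $d\in F$ and $(P',Q')\in\cA_{n-1}$. Let $(S',x',r')$ and $(X',w')\in\mathfrak{sp}(W')\times W'$ have invariants $(P',Q')$. Write $W=F\se\oplus W'\oplus F\sff$, with $\ip\se\sff=1$ and $W'$ orthogonal to $\se,\sff$. Consider the data
\begin{gather}
S=\begin{pmatrix}d&r'\\x'&S'\end{pmatrix},\qquad x=e_1,\qquad r=e_1^{\mathsf t};\label{eq:normlin}\\
w=\se,\qquad X\se=\sff,\qquad X\sff=w'+d\se,\qquad Xv=X'v+\ip{w'}v\se\quad(v\in W').\label{eq:normsp}
\end{gather}
In both cases, block elimination shows that the rational function attached to the datum is $(T-d-Q'/P')^{-1}$. So both data have invariants $(P,Q)$.

\begin{lemma}\label{lem:unit}
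For $\nu=1$ we have $\cJ^\circ(P,Q)=\mathbf 1_\cO(d)\cJ^\circ(P',Q')$ and $\cI^\circ(P,Q)=\mathbf 1_\cO(d)\cI^\circ(P',Q')$.
\end{lemma}
\begin{proof}
A lattice with $e_1\in\Lambda$ and $e_1^{\mathsf t}\Lambda\subset\cO$ has the form $\cO e_1\oplus\Lambda'$. Its weight vanishes unless $d\in\cO$ and $r'\Lambda'\subset\cO$. In that case the weight is $\cW(S',x';\Lambda')$, by Lemma \ref{lem:ell}.

An $X$-stable selfdual lattice containing $\se$ also contains $\sff$, so it equals $\cO\se\oplus L'\oplus\cO\sff$ with $L'$ selfdual. By \eqref{eq:normsp}, such a lattice is $X$-stable exactly when $d\in\cO$, $w'\in L'$ and $X'L'\subset L'$.
\end{proof}

\section{The induction}

\begin{proof}[Proof of Theorem \ref{thm:LieFL}]
Let $n\ge1$, assume the theorem in rank $n-1$, and put $\Phi=\cJ^\circ-\cI^\circ$. It is supported on integral pairs $(P,Q)$. The basic vectors are fixed by $\bl(1)$ and $\sa^\vee(1)$. On the symplectic side this uses that $\mathfrak{sp}(L)$ is selfdual for the trace form, as $p$ is odd.

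\emph{Step 1: $\nu\in\varpi\cO$ on the support of $\Phi$.} Scaling $r$, or the symplectic form, by a unit does not change the lattice sums. So $\Phi$ is invariant under $Q\mapsto uQ$ for $u\in\cO^\times$. The claim follows from Lemma \ref{lem:unit}.

\emph{Step 2: $P\equiv T^n\bmod\varpi$ on the support of $\Phi$.} By local constancy we may suppose that $P$ is separable and $P(0)\ne0$. If $\Phi(P,\cdot)\ne0$, then $s=s_{\Psi^\circ}-s_{\varphi^\circ}$ is nonzero. It is fixed by $\bn(\varpi^{-1})$, by Step 1, and by $\bl(\tau)$, by Proposition \ref{prop:fibre}. The matrix coefficients of a unitary principal series vanish at infinity, so the stabilizer of $s$ is compact. Hence the trace $2+\tau/\varpi$ of $\bn(\varpi^{-1})\bl(\tau)$ is integral in every factor of $K$. All roots of $P$ therefore have positive valuation.

\emph{Step 3: $\Phi=0$.} Suppose that $\nu\in\varpi^m\cO$ on the support of $\Phi$. By Theorem \ref{thm:fourier}, our operators act on the quotient of $\cV\oplus\cV'$ by the matching pairs. The class of $(\Psi^\circ,\varphi^\circ)$ is fixed by $\sa(\varpi^{-m})$ and by $\bl(1)$. By \eqref{eq:relations}, it is also fixed by $\sbb(\varpi^{-m})$. Thus
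\[
\Phi(P-\varpi^{-m}Q,Q)=\Phi(P,Q).
\]
If $\Phi(P,Q)\ne0$, Step 2 applies at both points and gives $Q\in\varpi^{m+1}\cO[T]$. In particular $\nu\in\varpi^{m+1}\cO$ on the support. By induction on $m$, $Q=0$ on the support. No point of $\cA_n$ has $Q=0$, so $\Phi=0$.
\end{proof}

\chapter{Smooth transfer from Fourier compatibility}\label{ch:transfer}

We prove Theorem \ref{thm:Lietransfer} by induction. Let $n\ge1$, and assume it in all smaller ranks.

\section{Away from the nilpotent cone}

We use the Lie algebra form of Zhang's transfer theorem \cite[Theorem 2.6 and \S\S3--4]{Zhang}. Let $F'$ be a $p$-adic field and $s\in F'^\times$. The theorem says that the following two spaces of functions of the regular invariants coincide.
\begin{itemize}
\item The $\GL_m(F')$-orbital integrals of the functions $(s,\det[x,Sx,\dots,S^{m-1}x])_{F'}\,\phi(S,x,r)$, where $\phi$ is a Schwartz function on triples of size $m$ over $F'$.
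\item The $\mathrm U(V)$-orbital integrals of families of Schwartz functions on $\mathrm{Herm}(V)\times V$, where $V$ runs over the Hermitian spaces of rank $m$ over $F'[\sqrt s]$.
\end{itemize}
The invariants are the characteristic polynomial of $S$ and the moments $rS^jx$, respectively $(w,S^jw)$. If $s$ is a square, the statement is a tautology.

\begin{proposition}\label{prop:away}
If $P_*\ne T^n$, the two spaces of Lie orbital integrals agree near $P_*$.
\end{proposition}
\begin{proof}
Write $P_*=T^k\prod_ip_i^{m_i}$, where the $p_i\ne T$ are distinct and irreducible. Then $k<n$. Let $F_i=F[T]/(p_i)$, and let $s_i\in F_i^\times$ be the class of $T$. We apply Lemma \ref{lem:slice} to the slices of type (ii).

\emph{Symplectic side.} A semisimple $X_*$ over $P_*$ decomposes $W$ as $W_0\oplus\bigoplus V_i$, with $\dim W_0=2k$. Each $V_i$ is a Hermitian space over $F_i[X_*]=F_i[\sqrt{s_i}]$, through
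\[
\Tr_{F_i/F}\bigl(c\,(w,w)_i\bigr)=\ip w{X_*cw}\qquad(c\in F_i).
\]
The classes of $X_*$ correspond to all families of Hermitian spaces $(V_i)$, and $H=\Sp(W_0)\times\prod\mathrm U(V_i)$.

On the slice, use the coordinates $S_i=X_i^2\in\mathrm{Herm}(V_i)$ and $w_i'=(S_i/s_i)^{1/4}w_i$, the roots being given by the binomial series. Then $X_i=X_*(S_i/s_i)^{1/2}$ and $\ip{w_i}{X_iS_i^jw_i}=\Tr_{F_i/F}(w_i',S_i^jw_i')_i$. So the orbital integrals near $P_*$ are spanned by products of an $\cI_{\varphi_0}$ of rank $k$ with unitary orbital integrals over the $F_i$.

\emph{Linear side.} Here $E=E_0\oplus E_u$ with $E_u=\bigoplus F_i^{m_i}$. The semisimple element is $0\oplus S_*$, and $H=\GL(E_0)\times\prod\GL_{m_i}(F_i)$. We identify rows with $F_i$-linear forms through the trace.

For $S=S_0\oplus S_u$ in the slice, put $R=(S_*^{-1}S_u)^{1/2}$. Fix a lift $\tilde m_{1\oplus S_*}$, and lift $m_{1\oplus S_u}$ to $\tilde m(S_u)=\tilde m_{1\oplus S_*}(\tilde m_{1\oplus R})^2$. The square does not depend on the choice of lift, so $\tilde m(S_u)$ is continuous in $S_u$. By \ref{C:comm},
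\[
\tilde d_h^{-1}\tilde m(S_u)\tilde d_h=\prod_i(s_i,\det h_i)_{F_i}\cdot\tilde m(S_u^h)\qquad(h\in H).
\]
The functional $\ell_{S_0,x_0}\circ\Pi_0\,u_{10}(x_u)\,\tilde m(S_u)$ spans $\cL_{(S|x)}$. Comparing transformation laws under $H$, as in Lemma \ref{lem:split}, we obtain
\[
\ell_{S,x}=c(P)\prod_i\bigl(s_i,\det[x_i,\dots,S_i^{m_i-1}x_i]\bigr)_{F_i}\cdot\ell_{S_0,x_0}\circ\Pi_0\,u_{10}(x_u)\,\tilde m(S_u),
\]
with $c(P)$ locally constant and nowhere zero.

The map $\Pi_0u_{10}(x_u)\tilde m(S_u)$ is surjective, and its value on each vector is locally constant in $(S_u,x_u)$. By a partition of unity, the orbital integrals near $P_*$ are spanned by products of a $\cJ_{\Psi_0}$ of rank $k$ with linear Jacquet--Rallis integrals over the $F_i$. The induction hypothesis and Zhang's theorem finish the proof.
\end{proof}

\section{The symplectic nilpotent cone}

Recall that multiplication by $\lambda^2$ scales the invariant measure on a nilpotent orbit $O$ by $|\lambda|^{\dim O}$.

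\begin{proposition}\label{prop:nullsp}
Let $\cD$ be a functional on $\cV'$ which is supported on nilpotent $X$ and invariant under $\Sp(W)$, $\Mp_2(F)$, $\sbb$ and $\sbb^\vee$. Then $\cD=0$.
\end{proposition}
\begin{proof}
Suppose not. Choose an orbit $O\ni X$ of maximal dimension in the projection of the support to $\fg$. It is open in that projection. By Frobenius descent, the restriction $\cD_O$ of $\cD$ to $O\times W$ is the integral over $O$ of the translates of a nonzero distribution $\cD_X$ on $W$. Let $\mu$ be a Jacobson--Morozov cocharacter, with $\mathrm{Ad}\,\mu(\lambda)X=\lambda^2X$, and let $W=\bigoplus W_i$ be its grading.

Let $w$ lie in the support of $\cD_X$. By $\sbb$-invariance, $X+tw^2\in O$ for small $t$. Hence $w^2\in[X,\fg]$, so that $w\otimes w\in X(W\otimes W)$.

Project to an irreducible $\mathfrak{sl}_2$-summand of $W$, written as $F[s]/(s^j)$ with $X$ acting as $s$. If $v(s)$ is the image of $w$, the condition gives $v(s)v(-s)\equiv0\bmod s^j$. So $v$ only involves monomials $s^k$ with $2k\ge j$, and their weights $2k-j+1$ are positive. Thus $\cD_X$ is supported on $W_{>0}$.

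By $\sbb^\vee$-invariance, the Fourier transform of $\cD_X$ is also supported on $W_{>0}$. Hence $\cD_X$ is invariant under translation by $W_{\ge0}$. It follows that $\cD_X$ is a multiple of the Haar measure of $W_{>0}$.

Put $e=\sum_{i>0}i\dim W_i$. Substituting with $\mu(\lambda)$, we find
\[
\cD_O\bigl(\varphi(\lambda^2\,\cdot,\cdot)\bigr)=|\lambda|^{e-\dim O}\cD_O(\varphi).
\]
Invariance under $\tm(\lambda^2)$ requires this factor to have absolute value $|\lambda|^{-\dim\fg}$. This is impossible, since $\dim O-e<\dim\fg$.
\end{proof}

\section{The linear nilpotent cone}

We regard $\cV$ as a space of sections over the frequency $S$ of the group $\{u_{12}(X)\}$.

\begin{proposition}\label{prop:nulllin}
Let $\cD$ be a functional on $\cV$ which is supported on nilpotent $S$ and invariant under $\GL_n(F)$, $\Mp_2(F)$, $\sbb$ and $\sbb^\vee$. Then $\cD=0$.
\end{proposition}
\begin{proof}
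Suppose that $\cD\ne0$.

\emph{Step 1: restriction to an orbit.} Choose $S$ in the support with orbit of maximal dimension, and let $\fz$ be its commutant in $\Mat_n(F)$. Frobenius descent gives a nonzero $\fz^\times$-invariant functional $\cD_S$ on the stalk at $S$.

Let $x^\vee\in E^*$ be the frequency of $\{u_{10}(v)\}$. The stalk can be viewed as a space of sections in the variables $(x,r)$, or $(x,y)$, or $(x^\vee,y)$. The operator $\sbb(t)$ covers $S\mapsto S+txr$, and $\sbb^\vee(t)$ covers $S\mapsto S+tyx^\vee$. As in the previous proof, $xr$ and $yx^\vee$ are tangent to the orbit on the respective supports of $\cD_S$. On these supports we therefore have
\begin{equation}\label{eq:supp}
rZx=0,\qquad\text{respectively}\qquad x^\vee Zy=0\qquad(Z\in\fz).
\end{equation}

\emph{Step 2: translation invariance.} Choose a Jordan basis $e_{i,k}$, for $1\le i\le m$ and $0\le k<j_i$, with $Se_{i,k}=e_{i,k+1}$ and $e_{i,k}=0$ for $k\ge j_i$. Fix a block and omit $i$. Apply \eqref{eq:supp} to the powers of $S$ on this block. It shows that the last nonzero coordinate of $r$ precedes the first nonzero coordinate of $x$. In particular $x_kr_k=0$, and likewise $y_kx_k^\vee=0$.

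Number the coordinates as
\[
(p_0,p_1,\dots,p_{2j-1})=(x_0,y_0,x_1,y_1,\dots,x_{j-1},y_{j-1}).
\]
Let $\mathsf t_{2k+1}$ be the group of translations of $y_k$, and put $\mathsf t_{2k+2}=\{u_{10}(te_k)\}$. These groups commute, and their frequencies are $r_k$ and $x^\vee_k$. The group $\mathsf t_s$ translates $p_s$ and fixes the other coordinates, while $\mathsf t_{2j}$ fixes all of them.

By the relations just found, $\cD_S$ is $\mathsf t_{s+1}$-invariant on $\{p_s\ne0\}$. It follows by induction that, on $\{p_l\ne0\}$, it is $\mathsf t_s$-invariant for every $s>l$. Indeed, suppose that it is $\mathsf t_s$-invariant there. Its difference with a $\mathsf t_{s+1}$-translate is then $\mathsf t_s$-invariant and supported on $\{p_s=0\}$, hence zero.

\emph{Step 3: a grading.} The \emph{type} of $(x,y)$ is the vector $(l_i)$, where $l_i$ is the first index with $p_{i,l_i}\ne0$. We put $l_i=2j_i$ if there is no such index. Choose a type which is minimal, for the product order, among those occurring in the support of $\cD_S$. Let $\mathcal C$ be the set of all points of this type. By minimality, $\mathcal C$ meets the support in a relatively open set. So $\cD_S$ restricts to a nonzero functional on sections over $\mathcal C$.

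Put $\rho_i=2j_i-l_i$. Let $\mu$ be the cocharacter of $\GL_n$ which gives $e_{i,k}$ the weight $2k+1-l_i$. The sum of its weights is $\Sigma=\sum_ij_i(j_i-l_i)$. The operator $\sigma(\lambda)=\tm(\lambda)\mu(\lambda)$ fixes $S$, and it scales $p_{i,s}$ by $\lambda^{l_i-s}$. The invariance of $\cD$ and the scaling of the measure on the orbit give
\begin{equation}\label{eq:hom}
\cD_S\circ\sigma(\lambda)=|\lambda|^{n^2-\dim\fz}\,\cD_S.
\end{equation}

For $i\ne i'$ with $j_i\ge j_{i'}$, the algebra $\fz$ contains the maps
\[
Z:e_{i,k}\mapsto e_{i',k},\qquad Z':e_{i',k}\mapsto e_{i,k+j_i-j_{i'}},
\]
extended by zero on the other blocks. Their $\mu$-degrees are $l_i-l_{i'}$ and $\rho_i-\rho_{i'}$. If one of these degrees were negative, then $1+Z$ or $1+Z'$ would lower the type of the points of $\mathcal C$, contradicting minimality. Hence
\begin{equation}\label{eq:order}
j_i\ge j_{i'}\ \Longrightarrow\ l_i\ge l_{i'}\ \text{ and }\ \rho_i\ge\rho_{i'}.
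\end{equation}

\emph{Step 4: a Fourier coefficient of $\theta$.} Consider the groups $\mathsf t_{i,s}$ with $s>l_i$, the operators $\sigma(\lambda)$, and the elements $1+Z$ with $Z\in\fz$ of positive degree. All of them preserve $\mathcal C$ and fix the coordinates $p_{i,l_i}$ on it. By the localization principle, we may give these coordinates fixed values.

Let $(x,y)$ be the point with those values and all other coordinates zero, and put $M=(S|x)$. We obtain a nonzero functional, with the same equivariance, of the form
\begin{equation}\label{eq:local}
\Psi\longmapsto\int\Lambda\bigl(\widehat{\mathsf t\Psi}(y)\bigr)\,d\mathsf t,\qquad\Lambda\in\cL_M.
\end{equation}
Here $\mathsf t$ runs over the product of the $\mathsf t_{i,s}$ with $l_i<s<2j_i$.

As a cocharacter of $\GL_{2n+1}$, $\sigma$ has weights $\mu+1$, $\mu-1$ and $0$ on the blocks $1$, $2$ and $0$. It fixes $M$. Its weights on $\ker S$ are the $\rho_i$, and its weights on $\coker S$ are the $-l_i$. If $x\in\im S$, then $\ker M$ has one additional weight $0$. Otherwise $\coker M$ loses one weight $0$.

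We check the invariance hypothesis of Lemma \ref{lem:stalk}(c). If $\rho_i>0$, then $\Lambda$ is fixed by $\mathsf t_{i,2j_i}$. When $x\in\im S$, these groups give the root groups from the additional vector into $\ker S$.

Next let $h=1+tZ$, with $Z\in\fz$ of positive degree. Its product with a suitable $\mathsf t$ fixes $(x,y)$. So $\Lambda$ is fixed by a unipotent element $d_hu_{10}(v)$, which acts on $\ker S$ and $\coker S$ as $h$ does. If $l_i>l_{i'}$ or $\rho_i>\rho_{i'}$, then $j_i>j_{i'}$ by \eqref{eq:order}. In the first case, the map $Z$ of Step 3 gives the corresponding root group on $\coker S$ and acts trivially on $\ker S$. In the second case, $Z'$ does the same with kernel and cokernel exchanged. Together these elements generate the required subgroup.

\emph{Step 5: the exponent.} Take $\lambda\in F^{\times2}$ with $|\lambda|\ne1$. The first sum in Lemma \ref{lem:stalk}(c) equals $2n^2+n-\Sigma$. By \eqref{eq:order}, $|\rho_i-\rho_{i'}|+|l_i-l_{i'}|=2|j_i-j_{i'}|$. Also
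\[
\sum_{i,i'}(\rho_i+l_{i'})=2mn,\qquad\dim\fz=\sum_{i,i'}\min(j_i,j_{i'})=mn-\sum_{i<i'}|j_i-j_{i'}|.
\]
The weight $0$ that is added or removed contributes $\sum(\rho_i-l_i)$ to the bracket in Lemma \ref{lem:stalk}(c), in both cases. Hence the exponent of $\Lambda$ is
\[
e=n^2+\frac n2-\frac\Sigma2-\frac12\dim\fz+\frac14\sum_i(\rho_i-l_i).
\]

We have $\widehat{h\Psi}(y)=|\det h|^{-1}\bd(h)\hat\Psi(h^{-1}y)$. Since $|\beta|=|\det|^{-1/2}$, this adds $-\Sigma/2$ to the exponent of \eqref{eq:local}. The change of variables in $\mathsf t$ adds $\sum_i\binom{\rho_i}2$. So \eqref{eq:hom} requires
\[
0=e-\frac\Sigma2+\sum_i\binom{\rho_i}2-(n^2-\dim\fz)=\frac12\dim\fz+\frac12\sum_i\bigl(j_i^2+(\rho_i-j_i)^2\bigr).
\]
The right side is positive, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lietransfer}]
On either side, let $\mathcal N$ be the space of functionals which annihilate all test vectors admitting a match. Its elements are invariant under $\GL_n(F)$, respectively $\Sp(W)$. They have nilpotent support, by Proposition \ref{prop:away}. By Theorem \ref{thm:fourier}, all our operators act on $\mathcal N$.

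Because of the support, $\bn(t)$ acts trivially on $\mathcal N$. So does $\Mp_2(F)$, which is generated by the conjugates of the $\bn(t)$. The operators $\sbb(s)$ and $\sbb^\vee(s)$ are commutators with $\bl(1)$, so they act trivially too. Propositions \ref{prop:nullsp} and \ref{prop:nulllin} now give $\mathcal N=0$.
\end{proof}

\chapter{Proof of Fourier compatibility}\label{ch:fourier}

We first treat $\sa^\vee$, for fixed $P$. We then express $\bl(t)$ through operators of rank $n-1$, and finally we compare the actions of the diagonal torus. Of Chapters \ref{ch:FL} and \ref{ch:transfer}, only the definitions of the operators, their elementary properties, and the normal forms of \S\ref{sec:unit} are used.

\section{A fixed spectral fibre}

This is a form of the classical comparison between the Weil representations of a hyperbolic plane and of a norm form. Compare \cite{BP,MW,Zhang}.

\begin{proof}[Proof of Proposition \ref{prop:fibre}]
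Uniqueness follows from the density of the big cell.

\emph{Linear side.} Identify $E$ with $K$ so that $S=\tau$, and identify $E^*$ with $K$ by the trace. The line $\cL_{(S|0)}$ is $\cL_{(1|0)}\circ\tilde m_S$. By \ref{C:comm}, $\bd(c)$ acts on it by $\eta(c)$ for $c\in K^\times$. So \eqref{eq:ell} gives
\begin{equation}\label{eq:ellS}
\ell_{S,x}=\eta(x)\,\ell^S\circ u_{10}(S^{-1}x)\qquad(x\in K^\times)
\end{equation}
for a fixed $\ell^S\in\cL_{(S|0)}$. The function $\phi_\Psi(x,r)=\ell^S(u_{10}(S^{-1}x)\Psi(r))$ lies in $\cS(K^2)$, and
\[
\cJ_\Psi(P,a)=\int_{K^\times\backslash\GL_n(F)}\int_{K^\times}\eta(x)\,\phi_{h\Psi}(x,a/x)\,\frac{dx}{|x|_K}\,dh.
\]
The conjugacy class of $S$ is closed, so the outer integral has compact support and reduces to a finite sum. This proves integrability.

The Fourier transform in $a$ of the inner integral is the value at $\gamma=\bn(b)$ of
\[
\gamma\longmapsto\int_K\hat\phi_{h\Psi}\bigl((x,0)\gamma\bigr)\eta(x)\,dx,
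\]
and this function belongs to $\mathrm{Ind}(\eta)$. Finally, $\sa^\vee(t)$ replaces $\hat\phi_\Psi(x,y)$ by $\hat\phi_\Psi(x+t\tau y,y)$. This is right translation by $\bl(t\tau)$.

\emph{Symplectic side.} There are finitely many conjugacy classes of $X$ over $P$, and they are closed. For each of them, $W$ is free of rank one over $K[X]=K[\sqrt\tau]$. Define $q_X:W\to K$ by $\Tr_{K/F}(c\,q_X(w))=\ip w{Xcw}$. Then $q_X$ is a multiple of the norm form, the invariant of $(X,w)$ is $a=q_X(w)$, and the centralizer $Z_X$ is the group of elements of norm one.

The measures $dw/|q_X(w)|_K$ and $da/|a|_K$ are Haar measures on $K[X]^\times$ and $K^\times$. Hence $dw$ is a constant times the product of $da$ with the Haar measure on the fibres. This proves integrability, and it gives
\[
\int_K\cI_\varphi(P,a)\psi_K(ab)\,da=\sum_Xc_X\int_{Z_X\backslash\Sp(W)}\int_W\varphi(h^{-1}Xh,h^{-1}w)\,\psi_K(bq_X(w))\,dw\,dh
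\]
with constants $c_X>0$. The outer integrals again have compact support.

Let $\omega_X$ be the Weil representation of $\SL_2(K)$ attached to $q_X$. For $\phi\in\cS(W)$, the function $\gamma\mapsto\int_W\omega_X(\gamma)\phi$ belongs to $\mathrm{Ind}(\eta)$, and this constructs $s_\varphi$. The Fourier kernel for $q_X$ is $\psi(2\ip w{Xw'})$. With $y=Xw'$ we have $q_X(y)=-\tau q_X(w')$. Thus $\omega_X(\bl(t\tau))$ multiplies $\hat\varphi(X,y)$ by $\psi(t\ip y{Xy})$, as $\sa^\vee(t)$ does.
\end{proof}

The separable $P$ with $P(0)\ne0$ are dense, and orbital integrals are locally constant. Hence $\sa^\vee(t)$ preserves matching, in every rank. It remains to treat $\Mp_2(F)$.

\section{Integration along lines}

For an orbital integral $\Phi$ of rank $n\ge1$, define a function on $\cA_{n-1}$ by
\[
\cR\Phi(P',Q')=\int_F\Phi\bigl((T-d)P'-Q',\,P'\bigr)\,dd.
\]
The integrand has compact support.

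\begin{proposition}\label{prop:descent}
On each side there is a linear map $D$, from the test space of rank $n$ to that of rank $n-1$, such that $\cR\cJ_\Psi=\cJ_{D\Psi}$, $\cR\cI_\varphi=\cI_{D\varphi}$, and
\begin{equation}\label{eq:key}
D\circ\bl(t)=\sa^\vee(t)\,\bl(t)\,\sa^\vee(t)\circ D.
\end{equation}
\end{proposition}
\begin{proof}
Use the representatives \eqref{eq:normlin} and \eqref{eq:normsp}. The stabilizer of $e_1^{\mathsf t}$, respectively of $\se$, is the semidirect product of the group of rank $n-1$ with a unipotent group $N_0$. Decompose the orbital integral accordingly, using a continuous section over the set of nonzero rows, respectively vectors.

The outermost integration, over that set, commutes with $\Mp_2(F)$. Its support is compact, because $\nu=1$ and the test vector has bounded support. It is therefore enough to consider the value of the test vector at $e_1^{\mathsf t}$, respectively $\se$, and to prove \eqref{eq:key} for the map $D_1$ given by integration over $N_0$ and $d$.

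\emph{Linear side.} Here $N_0=\{1+ve_1^{\mathsf t}:v\in F^{n-1}\}$, and it acts on $\theta$ by $u_{1'\si}(v)u_{2'\sj}(v)$. By Lemma \ref{lem:ell}(a),
\[
D_1\xi(r')=\iint\pi\bigl(u_{01}((d,r'))\,u_{1'\si}(v)u_{2'\sj}(v)\,\xi\bigr)\,dv\,dd.
\]
By \eqref{eq:FJ} and Fourier inversion, this lies in $\cS(F^{n-1},\theta^\flat)$ and
\[
\widehat{D_1\xi}(y)=\int\pi_0\Bigl(\mathsf u\begin{pmatrix}v&y\\0&v\end{pmatrix}\xi\Bigr)\,dv.
\]
Here $\mathsf u(\cdot)$ is the unipotent element with the given entries in the rows $(1',2')$ and the columns $(\si,\sj)$.

The element $u_{21}(t1_n)$ is the product of $u_{\sj\si}(t)$ and $u_{2'1'}(t1_{n-1})$. By \ref{E:der}, $\pi_0\circ\bl(t)=\bl(t)\circ\pi_0$. Moreover,
\[
\bl(-t)\begin{pmatrix}v+ty&y\\0&v+ty\end{pmatrix}\bl(t)=\begin{pmatrix}v+2ty&y\\-t^2y&v\end{pmatrix}.
\]
Replace $v$ by $v+ty$ in the integral. In the block notation of $\theta^\flat$, we obtain
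\[
\widehat{D_1\bl(t)\xi}(y)=\bl(t)\,u_{10}(2ty)\,u_{20}(-t^2y)\,\widehat{D_1\xi}(y)=u_{10}(ty)\,\bl(t)\,u_{10}(ty)\,\widehat{D_1\xi}(y).
\]
This is \eqref{eq:key}.

\emph{Symplectic side.} Put $u\cdot v=\frac12((u+v)^2-u^2-v^2)\in\fg$, and write
\[
X=-\nu\,\sff^2-2\,\sff\cdot u+X'-2\zeta\,\se\cdot\sff+2\,\se\cdot w'+d\,\se^2,\qquad u,w'\in W',\ X'\in\mathfrak{sp}(W').
\]
Polarizing $\tr(u^2v^2)=-\ip uv^2$ gives
\begin{equation}\label{eq:form}
\tfrac12\tr X^2=\nu d+2\ip{w'}u+\zeta^2+\tfrac12\tr X'^2.
\end{equation}
The element \eqref{eq:normsp} has coordinates $(\nu,u,X',\zeta,w',d)=(1,0,X',0,w',d)$. The group $N_0$ consists of the maps
\[
\se\mapsto\se,\qquad\sff\mapsto\sff+u+\zeta\se,\qquad v\mapsto v+\ip uv\se\quad(v\in W').
\]
Such a map moves that point to $(1,u,X'-u^2,\zeta,w'-X'u-\zeta u,d+*)$, where $*$ does not depend on $d$. So $D_1\varphi(X',w')$ is the integral of $\varphi$ at this point over $u$, $\zeta$ and $d$. It is a Schwartz function.

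Fix $y\in W'$, and put
\[
\phi_u(X')=\iiint\varphi(1,u,X',\zeta,w',d)\,\psi\bigl(2\ip{w'}y+2\zeta\ip uy\bigr)\,d\zeta\,dw'\,dd.
\]
On $\cS(\mathfrak{sp}(W'))$, let $\mathsf M(Z)$ be multiplication by $\psi(\tr X'Z)$, and let $\mathsf T(Z)$ be translation of the argument by $Z$. Then
\[
\widehat{D_1\varphi}(\cdot,y)=\int_{W'}\mathsf H(u)\phi_u\,du,\qquad\mathsf H(u)=\mathsf M(-2u\cdot y)\,\mathsf T(-u^2).
\]

We compute the action of $\bl(t)$ on the four summands of \eqref{eq:form} separately.
\begin{itemize}
\item On the first, it fixes the point $(1,0)$ at which the partial Fourier transform in $d$ is evaluated.
\item On the second, it replaces $(u,y)$ by $(u+ty,y)$.
\item On the third, it multiplies by $\psi(-t\ip uy^2)$.
\item On the fourth, it is the operator $\bl(t)$ of rank $n-1$.
\end{itemize}
Hence
\[
\widehat{D_1\bl(t)\varphi}(\cdot,y)=\int_{W'}\psi(-t\ip uy^2)\,\mathsf H(u-ty)\,\bl(t)\,\phi_u\,du.
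\]
The operator $\bl(t)$ commutes with translations. After a Fourier transform one checks that
\[
\mathsf M(Z)\bl(t)=\psi(\tfrac t2\tr Z^2)\,\bl(t)\,\mathsf M(Z)\mathsf T(tZ).
\]
Take $Z=ty^2-2u\cdot y$. Then $\frac12\tr Z^2=\ip uy^2$, and
\[
\mathsf H(u-ty)=\mathsf M(ty^2)\mathsf M(Z)\mathsf T(-u^2-tZ),\qquad\mathsf M(ty^2)\mathsf H(u)=\mathsf M(Z)\mathsf T(-u^2).
\]
It follows that
\[
\psi(-t\ip uy^2)\,\mathsf H(u-ty)\,\bl(t)=\mathsf M(ty^2)\,\bl(t)\,\mathsf M(ty^2)\,\mathsf H(u).
\]
Since $\sa^\vee(t)$ acts at $y$ by $\mathsf M(ty^2)$, this proves \eqref{eq:key}.
\end{proof}

\section{The diagonal torus and the end of the proof}

Assume Theorem \ref{thm:fourier} in rank $n-1$. In rank $0$ all operators are trivial, so there is nothing to prove. By Proposition \ref{prop:descent},
\begin{equation}\label{eq:stable}
\text{the relation }\cR\cJ_\Psi=\cR\cI_\varphi\text{ is preserved by every }\bl(t).
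\end{equation}

The operator $\tm(\lambda)$ commutes with $\bd(h)$, and $u_{01}(y)\tm(\lambda)=\tm(\lambda)u_{01}(\lambda y)$. By the uniqueness in \eqref{eq:ell},
\[
\ell_{S,x}\circ\tm(\lambda)=c(\tm(\lambda))\,\ell_{\lambda^2S,\lambda x}
\]
for a character $c$. On the symplectic side, $\tm(\lambda)\varphi(X,w)=c'(\tm(\lambda))\varphi(\lambda X,w)$. The two substitutions induce the same map of $\cA_n$, and this map multiplies $\nu$ by $\lambda$. The ratio $\chi=c/c'$ descends to a character of $F^\times$.

Let $b=\tm(\lambda)\bn(\kappa/\lambda)$, which has first row $(\lambda,\kappa)$. Up to nonzero factors, the values of $\cR\cI_{b\varphi}$ are the integrals
\begin{equation}\label{eq:lines}
\int_F\cI_\varphi(P-tQ,Q)\,\psi(\kappa t)\,dt\qquad\text{with }\nu(Q)=\lambda.
\end{equation}
The same holds for $\cJ$, with the same factors multiplied by $\chi(\lambda)$.

Suppose that $\Psi$ and $\varphi$ match. Applying \eqref{eq:stable} to the pair $(b\Psi,\chi(\lambda)b\varphi)$, we get
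\begin{equation}\label{eq:bigcell}
\cR\cJ_{\gamma\Psi}=\chi(\lambda)\,\cR\cI_{\gamma\varphi}
\end{equation}
for all $\gamma\in\Mp_2(F)$ with upper left entry $\lambda\ne0$.

\begin{lemma}\label{lem:chi}
The character $\chi$ is trivial.
\end{lemma}
\begin{proof}
\emph{The case $n\ge2$.} Every compactly supported locally constant function on the regular locus is an integrand, on either side. So there is a matching pair whose orbital integral is nonzero at $(T^n,1)$, a point at which $\nu=0$. Both vectors are fixed by $\bl(s)$ for small $s$.

Suppose that $\chi(\lambda_0)\ne1$, and put $s=(\lambda_0-1)\lambda/\kappa$. The element $b\,\bl(s)$ has upper left entry $\lambda\lambda_0$. Comparing \eqref{eq:bigcell} for $b$ and for $b\,\bl(s)$, we see that \eqref{eq:lines} vanishes whenever $0<|\lambda|<\varepsilon|\kappa|$, for some fixed $\varepsilon>0$. Let $(P,Q)$ tend to $(T^n,1)$. Then the Fourier transform of the nonzero Schwartz function $t\mapsto\cI_\varphi(T^n-t,1)$ vanishes at every $\kappa\ne0$. This is absurd.

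\emph{The case $n=1$.} By \eqref{eq:form}, $c'(\tm(\lambda))=\gamma_1(\tm(\lambda))|\lambda|^{3/2}$, where $\gamma_1$ is the character attached to the form $\zeta^2$.

Let $\ell^d\in\cL_{(d|0)}$ be as in \eqref{eq:ellS}. That formula gives $\ell^1\circ\tm(\lambda)=c(\tm(\lambda))\ell^{\lambda^2}$. By \eqref{eq:ell} and Lemma \ref{lem:stalk}(b),
\[
\ell^d=\ell_{0,1}\circ\mathsf w(d),\qquad\mathsf w(d)=u_{10}(-1/d)u_{01}(d)u_{10}(-1/d).
\]
Therefore $\ell^{\lambda^2}=\ell^1\circ t_\lambda$, where $t_\lambda=\mathsf w(1)^{-1}\mathsf w(\lambda^2)$. This is the Steinberg element $h_\alpha(\lambda^{-2})$ for the root of $u_{01}$, and $t_\lambda t_{\lambda_0}=t_{\lambda\lambda_0}$.

The functional $\ell^1$ is invariant under $u_{01}$ and $u_{02}$. It is thus a Whittaker functional on the module in \ref{E:three}, given by evaluation at $y=1$ for the form $y^2$. So there is a vector $\xi$ such that, for all small $\lambda$,
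\[
c(\tm(\lambda))\,\ell^1(t_\lambda\xi)=\ell^1(\tm(\lambda)\xi)=\gamma_1(\tm(\lambda))|\lambda|^{1/2}.
\]
The germ of $\ell^1(t_\lambda\xi)$ at $\lambda=0$ depends only on the image of $\xi$ in the Jacquet module for the order $0,1,2$. By \ref{E:Jac}, $\ell^1(t_{\lambda\lambda_0}\xi)=|\lambda_0|^{-1}\ell^1(t_\lambda\xi)$ for fixed $\lambda_0$ and small $\lambda$. Taking the ratio of the displayed identities at $\lambda\lambda_0$ and at $\lambda$ gives $c=c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Let $\Psi$ and $\varphi$ match. By \eqref{eq:bigcell} and Lemma \ref{lem:chi}, $\cR\cJ_{\gamma\Psi}=\cR\cI_{\gamma\varphi}$ for a dense set of $\gamma\in\Mp_2(F)$. Since the vectors are smooth, the equality holds for all $\gamma$.

Replace $\gamma$ by $b\gamma$ and use \eqref{eq:lines}. The functions $\cJ_{\gamma\Psi}$ and $\cI_{\gamma\varphi}$ then have the same Fourier transform along every line $t\mapsto(P-tQ,Q)$ with $\nu\ne0$. So they agree on $\{\nu\ne0\}$, and hence on $\cA_n$ by local constancy. The operators $\sa(t)$, $\sbb(t)$ and $\sa^\vee(t)$ have already been treated.
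\end{proof}

\appendix
\chapter{Technical lemmas on the exceptional representation}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:stalk}]
The structure of the modules $\theta_M$ is due to Kaplan \cite{Kaplan}. We derive the form that we need from \ref{E:Jac} and \ref{E:der}.

(a) The group $U$ is generated by $u_{0\sj}$, by $u_{02'}$, by $u_{1'\sj}$ and $u_{\si\sj}$, and by the group $U^\flat$ attached to $\theta^\flat$. Take coinvariants in this order. This amounts to passing to $\phi_\xi$, setting its second variable equal to zero, integrating over the other two, and projecting to $\theta^\flat_{(S'|x')}$.

(b), (c) Choose $\sigma$-homogeneous bases of the source and target in which $M$ is a partial permutation matrix. For (b), take $\sigma=1$. After reordering the bases, apply (a) once for each nonzero entry. This identifies $\theta_M$ with the untwisted Jacquet module, along $\mathrm{Hom}(\coker M,\ker M)$, of an exceptional representation of $\tGL(\ker M\oplus\coker M)$. If $M$ has rank $n$, this is a line.

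If $g$ lies over the Levi element $(b,a)$ attached to $U^\flat$, then \eqref{eq:FJ} gives
\[
\pi\circ g=|\det b|^{1/2}|\det a|^{-1/2}\,g\circ\pi.
\]
At each step, $\sigma$ has equal weights on the two coordinates being removed. Dividing $\sigma(\lambda)$ by a central element, which acts by a unitary scalar, we may assume that these weights are zero. The displayed factor then contributes half the sum of the weights $\alpha-\alpha'$ of the removed row and column. The total contribution of all steps is $\frac12\sum(\alpha-\alpha')-\frac12\sum(\kappa-\gamma)$.

The same computation shows that the squares in the diagonal torus of $\GL(\im M)$, viewed inside the stabilizer, act on $\theta_M$ by scalars. Every root group in $\GL(\im M)$, or in the unipotent radical of the stabilizer, is contracted by such an element. By smoothness, these root groups act trivially. Thus a unipotent element of the stabilizer acts through its image in $\GL(\ker M)\times\GL(\coker M)$. This proves (b).

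In (c), it follows that $\Lambda$ factors through the Jacquet module for the full group of positive $\sigma$-weight in $\GL(\ker M\oplus\coker M)$. Here we use $\kappa\ge\gamma$. Adding the exponent given by \ref{E:Jac} yields the formula for $e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ell}]
Let $\mathsf s$ be a lift of the transposition of $\si$ and $0$. By Lemma \ref{lem:stalk}(a),
\begin{equation}\label{eq:swap}
\cL_{(S'|x')}\circ\pi\circ\mathsf s=\cL_{(1\oplus S'|x')}.
\end{equation}
By \ref{C:comm}, $\mathsf s$ commutes with $\bd(1\oplus h')$. The map $\pi$ intertwines $\bd(1\oplus h')$ and $\bd(h')$ up to a character of $h'$. Taking $(S'|x')=(1|0)$ in \eqref{eq:swap} shows that this character is trivial.

(a) By \eqref{eq:ell}, we may assume that $(d,r')=0$. Then $\ell_{S,e_1}=\ell'_{S',x'}\circ\pi$ for a unique $\ell'_{S',x'}\in\cL_{(S'|x')}$. It suffices to show that the family $\ell'$ satisfies \eqref{eq:ell}. The first rule follows from the equivariance of $\pi$.

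For the second rule, let $y$ be a row of length $n-1$, and put
\[
h=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad S_y=Sh=\begin{pmatrix}0&0\\x'&S'+x'y\end{pmatrix},\qquad y'=(0,y)S_y.
\]
Then $S_y=S^h+e_1y'$. Since $\beta$ is trivial on unipotent elements,
\[
\ell_{S_y,e_1}=\ell_{S,e_1}\circ u_{\si1'}(y)\,u_{\sj2'}(y)\,u_{01}(y').
\]
The product of the last two factors is unipotent and stabilizes $(S_y|e_1)$. It can therefore be dropped, by Lemma \ref{lem:stalk}(b). As $\pi$ intertwines $u_{\si1'}(y)$ with the element $u_{01}(y)$ for $\theta^\flat$, the second rule follows.

(b) After a change of basis, $E_1$ is spanned by the first coordinates. Let $\Pi_0$ be the composite of $\dim E_1$ successive maps $\pi\circ\mathsf s$. The assertions follow from \eqref{eq:swap} and the equivariance of $\pi$, except for the invariance under $h_1$.

For this, choose $b\in\GL(E_0\oplus F)$ whose first rows are $(S_0|x_0)$. A lift of $b$ carries $\cL_{(1|0)}$ to $\cL_{(S_0\oplus1|x_0)}$. It commutes with $\bd(1\oplus h_1)$ by \ref{C:comm}, and this operator acts trivially on $\cL_{(1|0)}$.

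(c) By \eqref{eq:FJ}, $\phi_{\xi^\circ}=\mathbf 1_{\cO^{2n-1}}\cdot\pi_0\xi^\circ$. So $\pi\xi^\circ=\pi_0\xi^\circ$, and this vector is spherical.

Suppose that it is zero. Conjugating by integral diagonal matrices, we see that $\xi^\circ$ has no unit frequency for $u_{0\sj}$. It is then fixed by $u_{0\sj}(\varpi^{-1}\cO)$ as well as by $u_{\sj0}(\cO)$. The images of these groups generate $\SL_2(F)$, so the groups themselves generate its nonsplit cover. This contradicts the fact that $\theta$ is genuine.

Iterating gives the assertion for $\Pi_0$. The case $E_0=0$ shows that $\cL_{(1|0)}$ does not annihilate $\xi^\circ$, so $\bd(\GL_n(\cO))$ fixes $\xi^\circ$. By (a), $\ell_{S,e_1}(\xi^\circ)\ne0$ when $S$ is the nilpotent companion matrix. The integral elements $d_h$ and $u_{01}(y)$ act transitively on the integral pairs that are cyclic modulo $\varpi$, and this gives the normalization. The assertion on the support holds because $U(\cO)$ fixes $\xi^\circ$.
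\end{proof}

\end{document}
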